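\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{biglemma}[theorem]{Lemma}
\newtheorem{bigdefinition}[theorem]{Definition}
\newtheorem{bigproposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bd}{\partial}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cF}{\mathcal{F}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[On Gromov's toric width problem]{The width of a toric band in a cube, a ball, or a positively curved manifold}
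\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We adapt Cant's estimate of Reeb chords by the growth rate of the Gutt--Hutchings capacities to Gromov's problem on the width of toric bands. For the sup norm, we show that the toric width of the unit cube in $\R^{n}$ is exactly $1/n$ when $n$ is a power of two, and that the toric width of the Euclidean unit ball has order $n^{-3/2}$. We also prove that a toric band of constant curvature $1$, or in a closed manifold of sectional curvature at least $1$, has width at most $\pi/(n-1)$. This asymptotically halves Gromov's bound $2\pi/n$, and the proof does not use scalar curvature. All upper bounds hold for rationally essential bands. The exponent for the Euclidean norm is not determined.
\end{abstract}
\maketitle

\section{Introduction}

A \emph{band} is a compact connected oriented smooth $n$-manifold $V$ whose boundary is divided into two non-empty unions of components $\bd_{-}V$ and $\bd_{+}V$. It is \emph{toric} if it is $T^{n-1}\times[-1,1]$. It is \emph{essential} if $[\bd_{+}V]$ has non-zero image in $H_{n-1}(\pi_{1}V;\Q)$; this includes $\Sigma\times[-1,1]$ for every closed oriented aspherical $\Sigma$.

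If $V$ carries a Riemannian metric, or is immersed in an $n$-dimensional Riemannian manifold or normed space, its \emph{width} is the infimum of the lengths of paths in $V$ from $\bd_{-}V$ to $\bd_{+}V$. The \emph{toric width} of a space is the supremum of the widths of the toric bands immersed in it.

Gromov raised the problem of estimating the toric width of the unit ball and the unit sphere \cite[\S3]{Gr18}. An iterated tube construction gave him a lower bound of order $n^{-3/2}$, and scalar curvature gave him an upper bound of order $n^{-1}$. Our first result shows that his construction cannot be improved when lengths are measured with the sup norm. Throughout, $n\ge2$.

\begin{theorem}\label{thm:sup}
Measure lengths in $\R^{n}$ with the sup norm.
\begin{enumerate}
\item An essential band immersed in the box $\prod[0,a_{i}]$ has width at most:
\[
\frac{1}{1/a_{1}+\dots+1/a_{n}}.
\]
This number is the toric width of the box whenever each $a_{i}\sum_{j}1/a_{j}$ is a power of two. In particular, the toric width of $[0,1]^{n}$ lies in $(1/2n,1/n]$, and it equals $1/n$ if $n$ is a power of two.
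\item An essential band immersed in the Euclidean unit ball has width at most $4\pi n^{-3/2}$, and the toric width of this ball is at least $n^{-3/2}$.
\end{enumerate}
\end{theorem}

The same method improves the known Riemannian bounds:

\begin{theorem}\label{thm:riem}
The width of an essential $n$-dimensional band is at most:
\begin{enumerate}
\item $\pi/n$, if it is immersed in the unit ball of any $n$-dimensional normed space;
\item $\pi/(n-1)$, if it has a metric of constant curvature $1$;
\item $\pi/(n-1)$, if it is immersed in a closed Riemannian $n$-manifold of sectional curvature at least $1$.
\end{enumerate}
\end{theorem}

For $n\ge4$, the earlier upper bounds known to us all come from scalar curvature. Gromov showed that a toric band with $\mathrm{Sc}\ge n(n-1)$ has width at most $2\pi/n$, which is optimal under that hypothesis \cite{Gr18}. See \cite{Ce,Ze} for the spinorial approach, and \cite{BZ} for a recent treatment of the singularities in high dimensions. For the Euclidean ball, this method gives a bound which is also asymptotic to $2\pi/n$; see \cite{Gr22,Gr24}.

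In \cite{Gr19}, Gromov observes that the inequality ought to be obvious for toric domains in the round sphere, and for bands of constant curvature in general, but that he could find no direct proof. Theorem \ref{thm:riem}(2) supplies one, with a smaller constant. For $n=3$ the constant $\pi/2$ is optimal, because of the Clifford torus, and for toric bands it is due to Zhu \cite{Zhu}; see also \cite{Ge}. To our knowledge, parts (2) and (3) are new for $n\ge4$, and so is Theorem \ref{thm:sup}.

\begin{remark}
Gromov posed his problem for Riemannian metrics, and there we fall short of a full solution. By Theorems \ref{thm:sup}(2) and \ref{thm:riem}(1), the Euclidean toric width of the Euclidean unit ball lies between $n^{-3/2}$ and $\pi/n$. We do not decide which exponent is correct.
\end{remark}

\begin{remark}
It was recently proved that closed manifolds of positive scalar curvature are rationally inessential \cite{OA}. We do not use this. A lower bound on scalar curvature alone cannot give a constant below $2\pi/n$.
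\end{remark}

Our starting point is the argument of Cant \cite{Ca}, which builds on \cite{Mo,BC}. A Legendrian $L\subset\bd\Omega$ without short Reeb chords gives an exact embedding of $D_{\epsilon}T^{*}L\times D(a)$ into $\Omega$. If $L$ is aspherical, the $k$th Gutt--Hutchings capacity \cite{GH} of this product grows at least like $ka$. Hence $a\le\liminf c_{k}(\Omega)/k$. A related bound for aspherical Lagrangians is proved in \cite{FL}.

The codisk bundle of a band of width $d$ contains a product of the same kind, with $a$ close to $2d$, because the codisk bundle of $[0,d]$ is a rectangle of area $2d$. An immersed band does not give a symplectic embedding, so Cant's theorem does not apply to it. We instead prove the counterpart of the inequality $c_{k}\ge ka$ directly on the loop space, where immersions cause no difficulty.

Let $S^{1}=\R/\Z$ act on loops by shifting the parameter. Cohomology is singular with rational coefficients, and $H^{*}_{S^{1}}(\mathrm{pt})=\Q[u]$.

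\begin{bigdefinition}
A \emph{height function} on a band is a continuous map $h:V\to[-2,2]$ equal to $\pm2$ on $\bd_{\pm}V$. A loop $\gamma$ in $V$ \emph{crosses $2k$ times} if there are $2k$ cyclically ordered times at which $h\circ\gamma$ is alternately greater than $1$ and less than $-1$.
\end{bigdefinition}

Given $h$, the set $V_{0}=\{|h|\le1\}$ is a compact subset of the interior $V^{\circ}$. Let $\cL_{k}$ be the space of contractible loops in $V^{\circ}$ which do not cross $2k+2$ times, with the uniform topology. Let $\cC\subset\cL_{k}$ consist of the loops lying in $V_{0}$.

\begin{theorem}\label{thm:tech}
Let $V$ be an essential band with a height function. There is a class $\sigma\in H^{n}(V^{\circ},V^{\circ}\setminus V_{0})$ with $\int_{V}\sigma=1$ such that, for every $k\ge0$, the class $u^{k}\sigma$ extends from the constant loops to a class:
\[
\xi_{k}\in H^{n+2k}_{S^{1}}(\cL_{k},\cL_{k}\setminus\cC).
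\]
\end{theorem}

In Euclidean space this has the following consequence. A \emph{family of rank $K$} consists of a unitary $S^{1}$-representation $E$ of complex dimension $K\ge1$ without non-zero fixed vectors, and a continuous equivariant map $w\mapsto\gamma_{w}$ from $E$ to the loop space of $\R^{n}$. We require that $\gamma_{0}=0$ and that the diameter of $\gamma_{w}$ tends to infinity with $|w|$.

\begin{bigproposition}\label{prop:family}
Let $V$ be an essential band immersed in $\R^{n}$, with a height function. For every family of rank $K$, some translate $x+\gamma_{w}$ lifts to a loop in $V$ which crosses $2K$ times.
\end{bigproposition}

\begin{example}\label{ex:ellipse}
The loops $\gamma_{w}(t)=\Re(we^{2\pi it})$, $w\in\C^{n}$, form a family of rank $n$. Thus every essential band in $\R^{n}$ is crossed $2n$ times by some, possibly degenerate, ellipse.
\end{example}

Call a closed connected oriented manifold $\Sigma$ \emph{rationally essential} if the band $\Sigma\times[-1,1]$ is essential.

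\begin{corollary}\label{cor:degree}
Let $P$ be a real polynomial on $\R^{n}$, and let $\Sigma$ be a compact component of $\{P=0\}$ on which $dP\ne0$. If $\Sigma$ is rationally essential, then $\deg P\ge n$. Equality is attained by a torus whenever $n$ is a power of two.
\end{corollary}
\begin{proof}
For small $\eta>0$, the component of $\{|P|\le2\eta\}$ containing $\Sigma$ is an essential band with height function $P/\eta$. Along the ellipse of Example \ref{ex:ellipse}, $P$ is a trigonometric polynomial of degree at most $\deg P$ with at least $2n$ sign changes. Hence $\deg P\ge n$.

For equality, put $P_{0}(x)=x$ and $\epsilon_{0}=1$, and then:
\[
\epsilon_{k+1}=\epsilon_{k}^{2}/2,\qquad P_{k+1}(x,y)=P_{k}(x)^{2}+P_{k}(y)^{2}-\epsilon_{k+1}.
\]
Then $P_{k}$ has degree $2^{k}$ on $\R^{2^{k}}$. By induction, it is a trivial smooth bundle over $(-\epsilon_{k},\epsilon_{k})$ with fibre $T^{2^{k}-1}$.
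\end{proof}

Corollary \ref{cor:degree} is in the spirit of Viterbo's restrictions on the real loci of Fano varieties; see \cite{Kh}. We end this section by noting that essentialness is needed.

\begin{example}
Spherical shells in the Euclidean unit ball have widths arbitrarily close to $1$ in every dimension. They are not essential when $n\ge3$.
\end{example}

\subsection{Outline of proof}

Theorem \ref{thm:tech} rests on the following classical fact.

\begin{bigproposition}[Sturm--Hurwitz \cite{Hu}]\label{prop:sturm}
Let $g:S^{1}\to\R$ be continuous, not identically zero, and orthogonal to all trigonometric polynomials of degree at most $k$. Then $g$ is alternately positive and negative at $2k+2$ cyclically ordered points.\hfill$\square$
\end{bigproposition}

Crossings are converted into length by:

\begin{biglemma}\label{lem:length}
Let $V$ have width $d$, and let $0<\eta<d/2$. There is a height function for which every loop crossing $2k$ times has length at least $2k(d-2\eta)$.
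\end{biglemma}
\begin{proof}
Take $h=h_{+}-h_{-}$, where $h_{\pm}=\max\{2-\operatorname{dist}(\cdot,\bd_{\pm}V)/\eta,0\}$. A point with $\pm h>1$ is within distance $\eta$ of $\bd_{\pm}V$.
\end{proof}

If the band is too wide, then all the loops we consider lie in $\cL_{k}$, and so they carry the class $\xi_{k}$. We show that this is impossible in two ways. For finite dimensional spaces of loops we use the localization formula (Lemma \ref{lem:local}). For Theorem \ref{thm:riem}(3) we push $\xi_{k}$ forward to the loop space of the ambient manifold and use:

\begin{bigproposition}[Goodwillie {\cite[\S V]{Go}}]\label{prop:goodwillie}
If $M$ is a closed simply connected manifold with free loop space $\Lambda M$, then the natural map $\Q[u,u^{-1}]\to u^{-1}H^{*}_{S^{1}}(\Lambda M)$ is an isomorphism.\hfill$\square$
\end{bigproposition}

As in \cite{Ca}, the constants in Theorems \ref{thm:sup}(1) and \ref{thm:riem}(3) appear in the limit $k\to\infty$. Three auxiliary topological lemmas are collected in Appendix \ref{app}.

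\subsection{Further questions}

Besides the Euclidean exponent, two points remain open.

\begin{conjecture}
For every $n$, the toric width of $[0,1]^{n}$ in the sup norm is $2^{-\lceil\log_{2}n\rceil}$.
\end{conjecture}

\begin{question}
Does the bound $\pi/(n-1)$ hold for every essential band of sectional curvature at least $1$, without a closed ambient manifold?
\end{question}

\subsection{Acknowledgements}

The strategy is taken from \cite{Ca}. The link between essentialness and powers of $u$ goes back to \cite{Go}, and was brought into symplectic topology by Zhao \cite{Zha}. Killing Fourier coefficients along a circle by a Borsuk--Ulam argument is an idea of Gromov, reported in \cite{Mi}. The zigzag loops in \S\ref{sec:sup} are the perfect splines of the theory of $n$-widths \cite{Pi}. The examples in \S\ref{sec:sup} and Corollary \ref{cor:degree} are versions of Gromov's tube construction \cite{Gr18}.

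\section{Proofs}

We prove Theorem \ref{thm:tech} and Proposition \ref{prop:family} first, and then Theorems \ref{thm:sup} and \ref{thm:riem}.

\subsection{Proof of Theorem \ref{thm:tech}}

Let $\psi(y)=\max\{y-1,0\}+\min\{y+1,0\}$. This function vanishes on $[-1,1]$, and elsewhere it has the sign of $y$. Define:
\[
F=(F_{0},\dots,F_{k}):\cL_{k}\to\R\oplus\C^{k},\qquad
F_{m}(\gamma)=\int_{0}^{1}\psi(h(\gamma(t)))e^{-2\pi imt}\,dt.
\]
This map is continuous, and it is equivariant when $S^{1}$ acts on the $m$th summand with weight $m$.

Suppose $F(\gamma)=0$. If $\psi\circ h\circ\gamma$ were not identically zero, then $\gamma$ would cross $2k+2$ times by Proposition \ref{prop:sturm}. This is excluded in $\cL_{k}$. Hence $F^{-1}(0)=\cC$.

Let $\Theta$ be the equivariant Thom class of $\R\oplus\C^{k}$. We obtain:
\[
F^{*}\Theta\in H^{2k+1}_{S^{1}}(\cL_{k},\cL_{k}\setminus\cC).
\]
On constant loops $F=(\psi\circ h,0)$, and the Euler class of $\C^{k}$ is $\pm k!\,u^{k}$. Therefore $F^{*}\Theta$ restricts to $\pm k!\,u^{k}\tau$, where $\tau\in H^{1}(V^{\circ},V^{\circ}\setminus V_{0})$ is the pullback under $\psi\circ h$ of the generator of $H^{1}(\R,\R\setminus0)$. The image of $\tau$ in $H^{1}(V,\bd V)$ is the coboundary of the indicator function of $\bd_{+}V$. It is thus Poincar\'e dual to $\pm[\bd_{+}V]$.

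Put $\Gamma=\pi_{1}V$. Since $V$ is essential, we can choose $\alpha\in H^{n-1}(\Gamma;\Q)$ such that $\sigma=\tau\smile\alpha$ has integral $1$.

The loops in the universal cover of $V^{\circ}$ form a principal $\Gamma$-covering of the space of contractible loops in $V^{\circ}$. The deck transformations commute with $S^{1}$, so there is an induced $\Gamma$-covering of the Borel construction of $\cL_{k}$. Its characteristic class associated with $\alpha$ is a class $\hat\alpha\in H^{n-1}_{S^{1}}(\cL_{k})$ which restricts to $\alpha$ on the constant loops. Then:
\[
\xi_{k}=\pm\frac{1}{k!}\,F^{*}\Theta\smile\hat\alpha
\]
has the required property.\hfill$\square$

\subsection{Proof of Proposition \ref{prop:family}}

Let $j:V\to\R^{n}$ be the immersion. Let $\cU$ be the space of triples $(x,w,\gamma)$, where $\gamma$ is a contractible loop in $V^{\circ}$ and $j\circ\gamma=x+\gamma_{w}$.

By Lemma \ref{lem:lift}, the equivariant projection $\cU\to\R^{n}\times E$ is a local homeomorphism. This makes $\cU$ an oriented manifold with a smooth circle action. Its fixed set consists of the constant loops, with $w=0$. It is a copy of $V^{\circ}$ with normal bundle $E$, and the Euler class of $E$ is $cu^{K}$ for some $c\ne0$.

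Let $C\subset\cU$ be the set where $\gamma$ lies in $V_{0}$. On $C$ the diameter of $\gamma_{w}$ is bounded. Hence $w$ is bounded, and then so is $x$. By Lemma \ref{lem:lift}, $C$ is compact.

Suppose that no loop in $\cU$ crosses $2K$ times. Then $\cU$ maps equivariantly to $\cL_{K-1}$, and $\xi_{K-1}$ pulls back to a class in $H^{*}_{S^{1}}(\cU,\cU\setminus C)$. By Lemma \ref{lem:local}:
\[
\int_{V^{\circ}}\frac{u^{K-1}\sigma}{cu^{K}}=\pm\frac{1}{cu}
\]
is a polynomial in $u$. This is a contradiction.\hfill$\square$

\medskip
Combining the proposition with Lemma \ref{lem:length} and letting $\eta\to0$ gives the form we will use. Let $V$ be an essential band of width $d$ immersed in $X\subset\R^{n}$, with lengths measured in any norm. Suppose that, in some family of rank $K$, every translate $x+\gamma_{w}$ contained in $X$ has length at most $\ell$. Then:
\begin{equation}\label{eq:main}
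2Kd\le\ell.
\end{equation}

\subsection{Proof of Theorem \ref{thm:sup}}\label{sec:sup}

\subsubsection*{Upper bound for boxes}
For $k\ge1$ and $w\in\C^{k}\setminus0$, put:
\[
p_{w}(t)=\Re\sum_{m=1}^{k}w_{m}e^{2\pi imt}.
\]
This function is non-constant and analytic. So there is a unique $c_{w}$ such that $\{p_{w}>c_{w}\}$ has measure $1/2$, and $c_{w}$ depends continuously on $w$. Let $g_{w}:S^{1}\to\R$ be the Lipschitz function of mean zero with:
\[
g_{w}'=|w|\operatorname{sign}(p_{w}-c_{w}),
\]
and put $g_{0}=0$. The map $w\mapsto g_{w}$ is equivariant for the weights $1,\dots,k$, and it is continuous by dominated convergence.

The function $g_{w}$ has total variation $|w|$ and at most $2k$ maximal intervals of monotonicity. Therefore:
\begin{equation}\label{eq:osc}
\max g_{w}-\min g_{w}\ge|w|/2k.
\end{equation}

Given a large number $\ell$, put $k_{i}=\lfloor\ell/2a_{i}\rfloor$. The loops $(g_{w^{1}},\dots,g_{w^{n}})$, with $w^{i}\in\C^{k_{i}}$, form a family of rank $\sum k_{i}$. If a translate of such a loop lies in the box, then \eqref{eq:osc} gives $|w^{i}|\le2k_{i}a_{i}\le\ell$ for all $i$. Its speed in the sup norm, and hence its length, is then at most $\ell$. By \eqref{eq:main}:
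\[
2d\sum_{i}\lfloor\ell/2a_{i}\rfloor\le\ell.
\]
Dividing by $\ell$ and letting $\ell\to\infty$ gives $d\sum1/a_{i}\le1$.

\subsubsection*{Lower bound for boxes}
Suppose $a_{i}=2^{m_{i}}d$, where the $m_{i}$ are integers with $\sum2^{-m_{i}}=1$. We show by induction on $n$ that the open box contains embedded toric bands of width arbitrarily close to $d$. For $n=1$ these are intervals.

For $n\ge2$, the largest $m_{i}$ is positive, and by parity it occurs at least twice. Say $a_{1}=a_{2}=a$. The box with sides $a/2,a_{3},\dots,a_{n}$ satisfies the same hypothesis with the same $d$.

Centre the first two coordinates $y=(y_{1},y_{2})$ at the origin. For a large even integer $p$, consider:
\[
\Phi(y,x_{3},\dots,x_{n})=(\|y\|_{p},x_{3},\dots,x_{n}).
\]
This map is $2^{1/p}$-Lipschitz for the sup norms. It exhibits an open subset of the original open box as a trivial smooth circle bundle over the new open box. So the preimage of a toric band of width $d'$ is a toric band of width at least $2^{-1/p}d'$. Letting $p\to\infty$ completes the induction.

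Now let $m=\lceil\log_{2}n\rceil$. The unit cube contains the box with $2n-2^{m}$ sides of length $1$ and $2^{m}-n$ sides of length $1/2$. For this box $\sum1/a_{i}=2^{m}$. Thus the toric width of the cube is at least $2^{-m}>1/2n$. This proves (1).

\subsubsection*{The Euclidean ball}
The unit ball contains a cube of side $2/\sqrt{n}$, so the lower bound in (2) follows from (1).

For the upper bound, let $K=\lceil n/2\rceil$. Let $E\subset\C^{n}$ consist of the lists of values at $1,\dots,n$ of the complex polynomials of degree less than $K$. It has dimension $K$, and each non-zero $w\in E$ has at least $N=n-K+1\ge n/2$ non-zero coordinates.

Let $\rho(w)$ be the $N$th largest of the numbers $|w_{i}|$. This function is continuous and homogeneous, and it is positive on $E\setminus0$. Let $v_{i}(w)$ be the point nearest to $w_{i}$ in the disk $\{|z|\le\rho(w)\}$. Then:
\[
\max_{i}|v_{i}|\le\rho,\qquad |v|^{2}\ge N\rho^{2}.
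\]
The loops $\gamma_{w}(t)=\Re(v(w)e^{2\pi it})$ form a family of rank $K$.

The mean value of $|x+\gamma_{w}|^{2}$ is $|x|^{2}+|v|^{2}/2$. So if $x+\gamma_{w}$ lies in the unit ball, then $\rho^{2}\le2/N\le4/n$. Its length in the sup norm is then at most $2\pi\rho\le4\pi/\sqrt{n}$. Since $2K\ge n$, \eqref{eq:main} gives $d\le4\pi n^{-3/2}$.\hfill$\square$

\subsection{Proof of Theorem \ref{thm:riem}}

Let $d$ be the width of $V$. In parts (2) and (3) we fix $0<\eta<d/2$ and use the height function of Lemma \ref{lem:length}.

\subsubsection*{Normed spaces}
Use the family of Example \ref{ex:ellipse}. It satisfies:
\[
\gamma_{w}(t+\tfrac12)=-\gamma_{w}(t),\qquad\gamma_{w}'(t)=2\pi\gamma_{w}(t+\tfrac14).
\]
If $x+\gamma_{w}$ lies in the unit ball, the first identity gives $\|\gamma_{w}(t)\|\le1$ for all $t$. The second then bounds the length by $2\pi$. By \eqref{eq:main}, $2nd\le2\pi$.

\subsubsection*{Constant curvature}
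For $n=2$, the bound $d\le\pi$ is the Bonnet--Myers argument applied to a shortest path between $\bd_{-}V$ and $\bd_{+}V$. So let $n\ge3$.

Let $\tilde V$ be the universal cover of $V^{\circ}$, and let $D:\tilde V\to S^{n}$ be the developing map, with holonomy $\Gamma\to SO(n+1)$. Identify the Grassmannian $G$ of oriented $2$-planes in $\R^{n+1}$ with the set of matrices $A\in\mathfrak{so}(n+1)$ which generate a rotation of minimal period $1$ in a $2$-plane and vanish on its orthogonal complement. The group $\Gamma$ acts on $G$ through the holonomy, preserving orientation.

Consider the pairs $(A,\gamma)$, where $A\in G$ and $\gamma$ is a loop in $\tilde V$ with:
\[
D\gamma(t)=e^{tA}D\gamma(0).
\]
Let $\cU$ be the quotient of this space by $\Gamma$. By Lemma \ref{lem:lift}, the map $(A,\gamma)\mapsto(A,\gamma(0))$ identifies $\cU$ with an open subset of the oriented manifold $G\times_{\Gamma}\tilde V$. The circle action on $\cU$ is the flow of the smooth vector field obtained by lifting the rotations.

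Each point of $\cU$ gives a contractible loop in $V^{\circ}$ of length at most $2\pi$. The set $C$ where this loop lies in $V_{0}$ is closed in the part of $G\times_{\Gamma}\tilde V$ over $V_{0}$, because a limit of such closed orbits is again one. Hence $C$ is compact.

The fixed set is:
\[
\cF=\{(A,y):AD(y)=0\}/\Gamma.
\]
It is a bundle over $V^{\circ}$ whose fibre at $y$ is the Grassmannian of oriented $2$-planes in $T_{y}V$. This fibre is the complex quadric of dimension $n-2$. The normal bundle of $\cF$ is the tautological plane bundle, on which $S^{1}$ acts with weight one. Its ordinary Euler class $e$ satisfies $\int e^{n-2}=\pm2$ on each fibre.

Suppose no loop in $\cU$ crosses $2n-2$ times. Then $\xi_{n-2}$ pulls back to $\cU$, and Lemma \ref{lem:local} says that:
\[
\int_{\cF}\frac{u^{n-2}\sigma}{u+e}
=\sum_{i\ge0}u^{n-3-i}\int_{\cF}(-e)^{i}\sigma=\pm\frac{2}{u}
\]
is a polynomial, which is false. Therefore $(2n-2)(d-2\eta)\le2\pi$. Let $\eta\to0$.

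\subsubsection*{Closed manifolds of positive curvature}
Let $j:V\to M$ be the immersion. Replace $M$ by its universal cover, which is compact, and replace $V$ by a component of the induced finite cover. The new band is essential and has width at least $d$. So we may assume that $M$ is simply connected, and oriented compatibly with $V$.

Let $\cX$ be the space of $H^{1}$ loops in $M$; its inclusion in $\Lambda M$ is equivariant and is a homotopy equivalence. Put:
\[
\cX_{\ell}=\Big\{\gamma\in\cX:\int_{0}^{1}|\gamma'|^{2}\le\ell^{2}\Big\}.
\]
Fix $k$, and choose $\ell>0$ such that $\ell^{2}$ is a regular value of the energy and:
\[
\ell<(2k+2)(d-2\eta).
\]
Regular values are dense, by Sard's theorem applied to spaces of broken geodesics.

Let $\cU$ be the space of pairs consisting of a loop in $\cX_{\ell}$ and a lift of it to a contractible loop in $V^{\circ}$. Let $C\subset\cU$ be the set where the lift lies in $V_{0}$. The lifts have length at most $\ell$, so they belong to $\cL_{k}$. Hence $\xi_{k}$ pulls back to $H^{n+2k}_{S^{1}}(\cU,\cU\setminus C)$.

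By Lemma \ref{lem:lift}, the projection $\cU\to\cX_{\ell}$ is a local homeomorphism which is proper on $C$. Over the constant loops it is the map $j:V^{\circ}\to M$. Applying Lemma \ref{lem:transfer}, we get a class:
\[
\zeta\in H^{n+2k}_{S^{1}}(\cX_{\ell})\quad\text{with}\quad\zeta|_{M}=u^{k}\mu,
\]
where $\mu\in H^{n}(M)$ has integral $1$.

The class $\zeta$ does not extend to $\cX$. Otherwise Proposition \ref{prop:goodwillie} would give $u^{a}\zeta\in\Q[u]$ for some $a\ge0$, and this fails after restriction to $M$. Consequently:
\begin{equation}\label{eq:nonzero}
H^{n+2k+1}_{S^{1}}(\cX,\cX_{\ell})\ne0.
\end{equation}

On the other hand, consider a closed geodesic of length $l\ge\ell$, parametrized by arc length. The index form is negative definite on the span of the fields $\sin(m\pi t/l)Y(t)$, where $Y$ is parallel and normal and $1\le m<l/\pi$. So the Morse index is at least $(n-1)(\ell/\pi-1)$.

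Morse theory on spaces of broken geodesics, with degenerate critical points handled by the perturbation of \cite[\S22]{Mil}, now gives:
\[
H^{i}(\cX,\cX_{\ell})=0\quad\text{for }i<(n-1)(\ell/\pi-1).
\]
By the spectral sequence of the Borel fibration, the equivariant groups vanish in the same range. Comparing with \eqref{eq:nonzero}:
\[
(n-1)(\ell/\pi-1)\le n+2k+1.
\]
Let $\ell$ increase to $(2k+2)(d-2\eta)$, divide by $2k$, and let $k\to\infty$. We obtain $(n-1)(d-2\eta)\le\pi$. Finally let $\eta\to0$.\hfill$\square$

\appendix

\section{On loop spaces and equivariant cohomology}\label{app}

We record three standard facts in the form used above.

\subsection{Lifting loops}

\begin{lemma}\label{lem:lift}
Let $j:N\to M$ be a local diffeomorphism between manifolds without boundary. The induced map on spaces of continuous loops is a local homeomorphism. Its restriction to the loops lying in a compact set $N_{0}\subset N$ is proper. The same statements hold for the contractible loops in $N$.
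\end{lemma}
\begin{proof}
Pull back a Riemannian metric from $M$. There is $\rho>0$, smaller than the relevant injectivity radii, such that $j$ maps the $\rho$-ball about each point of $N_{0}$ diffeomorphically onto the $\rho$-ball about its image. These maps preserve the distance to the centre.

Let $\gamma$ lie in $N_{0}$. Every loop $\rho$-close to $j\circ\gamma$ then has a unique lift $\rho$-close to $\gamma$, and this lift varies continuously. Every loop lies in some compact set, so the first claim follows.

By the same property, the lifts in $N_{0}$ of an equicontinuous set of loops are equicontinuous. The second claim follows from the Arzel\`a--Ascoli theorem. Finally, the contractible loops form an open and closed subset.
\end{proof}

\subsection{Localization}

\begin{lemma}[\cite{AB,BV}]\label{lem:local}
Let $\cU$ be an oriented manifold with a smooth circle action. Let $\cF$ be its fixed set, and let $e(\nu)$ be the equivariant Euler class of the normal bundle of $\cF$. If $C\subset\cU$ is compact and invariant and $\xi\in H^{*}_{S^{1}}(\cU,\cU\setminus C)$, then:
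\[
\int_{\cF}\frac{\xi|_{\cF}}{e(\nu)}\in\Q[u].
\]
\end{lemma}
\begin{proof}
For closed $\cU$, the localization formula identifies this integral with $\int_{\cU}\xi$, which lies in $\Q[u]$. In general, choose a compact invariant neighbourhood of $C$ with smooth boundary. By excision, $\xi$ defines a class on its double, supported in one copy of $C$. Apply the formula to the double.
\end{proof}

\subsection{Summing over sheets}

\begin{lemma}\label{lem:transfer}
Let $p:U\to X$ be an equivariant local homeomorphism of metrizable $S^{1}$-spaces. Let $C\subset U$ be a closed invariant set on which $p$ is proper. There is a map:
\[
p_{!}:H^{*}_{S^{1}}(U,U\setminus C)\to H^{*}_{S^{1}}(X)
\]
which commutes with restriction to invariant subspaces of $X$. Suppose moreover that the actions are trivial, that $X$ is a closed oriented $n$-manifold, and that $U$ is oriented by $p$. Then $p_{!}$ is $\Q[u]$-linear and preserves the integrals of classes in $H^{n}(U,U\setminus C)$.
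\end{lemma}
\begin{proof}
First ignore the action. For $x\in X$, the set $C\cap p^{-1}(x)$ is finite. By properness, $x$ has an open neighbourhood $O$ such that $C\cap p^{-1}(O)$ is covered by disjoint open sets $O_{1},\dots,O_{r}$, each mapped homeomorphically onto $O$.

Call a singular simplex small if it lies in such a set $O$. Send a small simplex to the sum of those of its lifts which meet $C$. Lifts are determined by one point, so this is the sum of the lifts to $O_{1},\dots,O_{r}$, modulo chains in $U\setminus C$. We thus have a chain map from the small chains of $X$ to the chains of $(U,U\setminus C)$. Let $p_{!}$ be the induced map on cohomology.

The construction commutes with restriction and with taking the product with a fixed space. For oriented manifolds, the chain map sends the fundamental class of $X$ to the orientation class of $U$ along $C$, as one checks at each point of $C$.

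For the equivariant statement, apply the construction to:
\[
U\times_{S^{1}}S^{2N+1}\to X\times_{S^{1}}S^{2N+1},
\]
with $N$ large compared with the degree.
\end{proof}

\end{document}
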